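\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=2.7cm]{geometry}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\D}{\mathbb D}
\newcommand{\Prob}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\e}{\varepsilon}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\Aut}{\mathsf{Aut}}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\dist}{dist}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[pro]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Invariant measures without parabolic automorphisms]{Invariant measures on K3 surfaces\\ without parabolic automorphisms}
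\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a finitely generated non-elementary group of automorphisms of a K3 surface. Assume that $\Gamma$ is not a Kummer group and that the canonical volume has a positive Lyapunov exponent. We show that an ergodic invariant measure with a positive exponent is the average on a finite orbit, or the volume, or the canonical area on part of a real algebraic surface. No parabolic automorphism is needed. For uniformly expanding groups this determines all invariant measures, and only finitely many ergodic ones are non-atomic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Non-elementary groups and hyperbolic measures}
Let $X$ be a K3 surface, $\Omega$ a holomorphic $2$-form on $X$ such that $\vol=\Omega\wedge\overline\Omega$ has mass $1$, and $\Gamma$ a finitely generated subgroup of $\Aut(X)$. The volume is $\Gamma$-invariant, and so is the area $|\Omega|$ on any invariant totally real surface. We assume throughout that $\Gamma$ is \textbf{non-elementary}: its image in $\mathsf{GL}(H^2(X;\Z))$ contains a free group of rank $2$. Then $X$ is projective, and the $\Gamma$-periodic curves form a contractible configuration $D_\Gamma$, possibly empty \cite{CDrandom,CDfinite}. The group is a \textbf{Kummer group} if it is induced by affine maps of an abelian surface of which $X$ is birationally a finite quotient.

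Fix a symmetric probability measure $\nu$ on $\Gamma$ whose support is finite, generates $\Gamma$ and contains the identity. An invariant probability measure $\mu$ is \textbf{hyperbolic} if
\[
\lambda=\lim_{n\to\infty}\frac1n\log\|D_x(f_{n-1}\circ\cdots\circ f_0)\|>0
\]
for $\mu$-almost every $x$ and $\nu^{\N}$-almost every $(f_i)$. For ergodic $\mu$, this holds if and only if $\mu$ has no $\Gamma$-invariant lift to $\mathbb P(TX)$ (see \cite{Led} and Lemma~\ref{lem:directions}). In particular the notion does not depend on $\nu$.

When $\Gamma$ contains a parabolic element, Cantat and Dujardin \cite[Thm.~A]{CD}, building on \cite{Cantat}, classified its ergodic invariant measures. Those which give no mass to algebraic subsets have a real analytic density, either on $X$ or on a totally real analytic surface in a Zariski open set. All of them are hyperbolic, and so is $\vol$ \cite[Thm.~1.3]{CDhyp}. The method of \cite{CD} rests on the genus one fibrations preserved by parabolic elements.

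Without such elements, the main result is due to Roda \cite{Roda}, who uses \cite{BEFR}. If there is no invariant curve, a hyperbolic ergodic stationary measure is invariant, and it is atomic, or absolutely continuous, or has absolutely continuous conditional measures on jointly integrable real curves in its stable and unstable manifolds. In the last case this does not say that the measure lives on a closed surface: the real curves could fill a dense subset of $X$.

\subsection{Classification}
We prove that these curves lie on an algebraic surface.

\begin{mthm}\label{thm:A}
Let $\Gamma$ be a finitely generated non-elementary group of automorphisms of a K3 surface $X$. Assume that $\Gamma$ is not a Kummer group and that $\vol$ is hyperbolic. There is a compact, $\Gamma$-invariant, semi-algebraic, totally real surface $Y\subset X$, possibly empty or singular, such that every hyperbolic ergodic $\Gamma$-invariant probability measure $\mu$ satisfies exactly one of the following.
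\begin{enumerate}[\rm(a)]
\item $\mu$ is the average on a finite orbit.
\item $\mu$ is the normalized restriction of $|\Omega|$ to an invariant subset of $Y$ of positive area.
\item $\mu=\vol$.
\end{enumerate}
\end{mthm}

A \textbf{real structure} is an antiholomorphic involution of $X$. Let $\mathcal R_\Gamma$ be the set of real structures that commute with a finite index subgroup of $\Gamma$. Theorem~\ref{thm:A} is obtained by applying the next result on a finite cover.

\begin{mthm}\label{thm:B}
Assume that $\vol$ is hyperbolic and that $X\setminus D_\Gamma$ is simply connected, for instance that $D_\Gamma=\emptyset$. Then $\mathcal R_\Gamma$ is finite, and the conclusion of Theorem~\ref{thm:A} holds with $Y=\bigcup_{\sigma\in\mathcal R_\Gamma}\Fix(\sigma)$.
\end{mthm}

\begin{rem}
(1) For a non-Kummer group $\Gamma$ containing a parabolic element, Theorem~\ref{thm:A} applies to all measures of types (c) and (d) in \cite[Thm.~A]{CD}. It places the analytic surfaces of \cite{CD} inside an algebraic one.

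(2) On Kummer surfaces there are invariant totally real surfaces which lie in no real locus \cite[\S9]{CD}. The subset in (b) may be a proper part of a component of $Y$ \cite[\S10]{CD}.

(3) Enriques surfaces are treated by passing to their K3 cover.
\end{rem}

\subsection{Finitely many invariant measures}
The measure $\nu$ is \textbf{uniformly expanding} if, for some $n$, one has $\int\log\|Df(v)\|\,d\nu^{*n}(f)>0$ for every unit tangent vector $v$. This condition is open. It holds if $\Gamma$ contains a parabolic element and preserves no proper algebraic subset, and it also holds for certain groups on Wehler surfaces that contain no parabolic element \cite{CDhyp}.

\begin{mcor}\label{cor:C}
Assume that $\nu$ is uniformly expanding. Every ergodic $\nu$-stationary probability measure, and in particular every ergodic $\Gamma$-invariant one, is the average on a finite orbit, or $\vol$, or the normalized area on the orbit of a connected component of $\Fix(\sigma)$ for some $\sigma\in\mathcal R_\Gamma$. Only finitely many of these measures are non-atomic.
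\end{mcor}

On K3 surfaces, this extends \cite[Cor.~B]{CD} and the corresponding case of \cite[Thm.~C]{CD} to groups without parabolic elements.

We do not obtain the classification with no hypothesis at all. It is expected that every ergodic invariant measure with Zariski dense support is hyperbolic (see \cite{Roda}); this is not proved here, for $\vol$ or for other measures. Outside the setting of Corollary~\ref{cor:C} we do not describe the boundary of the subset in (b), and we do not treat rational surfaces.

\subsection{Comments on the proofs}
We first show that the conditional measures on stable manifolds are carried by points, real lines or planes. This overlaps with \cite{Roda}, but invariance of $\mu$ allows a short proof which tolerates invariant curves. A drift argument in the style of Benoist--Quint \cite{BQ}, Eskin--Mirzakhani \cite{EM} and Brown--Rodriguez Hertz \cite{BR} then shows that $\mu$ is rectifiable in the case of lines. Adapting Journ\'e's lemma \cite{Journe,dlL} and Forelli's theorem \cite{Forelli}, we obtain a germ of real structure $\sigma$ at almost every point. None of this uses the hypothesis on $\vol$.

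The main problem is to extend $\sigma$ to $X$. This is analogous to Inou's theorem on local conjugacies between rational maps \cite{Inou}, but no uniformization theorem is available here. A priori $\sigma$ respects only the stable manifolds of real points. We prove that it respects almost all stable manifolds, by counting sections on its domain of existence: the Ohsawa--Takegoshi theorem would otherwise produce more sections than the real stable manifolds allow. Hartogs-type arguments, and a duality argument going back to Sibony \cite{Sibony}, then show that this domain is a covering of $X\setminus D_\Gamma$.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects preliminaries. The germ $\sigma$ is constructed in Sections~\ref{sec:cond} and~\ref{sec:germ}. Section~\ref{sec:vol} concerns the volume, and Section~\ref{sec:count} contains the counting argument. The theorems are proved in Section~\ref{sec:proof}.

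\section{Stable manifolds and currents}\label{sec:prelim}

In this section $\mu$ is hyperbolic, and either ergodic or equal to $\vol$. We write $\D_r$ for the disc of radius $r$ in $\C$, and $\D=\D_1$.

\subsection{The random walk}
Let $\cA=(\supp\nu)^{\N}$, with the shift $\theta$ and the measure $\Prob=\nu^{\N}$. For $a\in\cA$ put $a^n=a_{n-1}\circ\cdots\circ a_0$. Fix $L\geq1$ such that the elements of $\supp\nu$ are $e^L$-Lipschitz. The invertible map
\[
\Phi(a,b,x)=\big((b_0^{-1},a_0,a_1,\dots),\ \theta b,\ b_0x\big)
\]
of $Z=\cA^2\times X$ preserves $\Prob^2\times\mu$. If $\mu$ is ergodic, so are $\Phi$ and its iterates. The exponents are $\pm\lambda$.

Let $E_a(x)$ and $W_a(x)$ be the stable line and stable manifold of $x$ for the sequence $(a^n)$; we call $W_a(x)$ a \textbf{leaf}. At $z=(a,b,x)$ the stable line of $\Phi$ is $E_b(x)$ and the unstable line is $E_a(x)$. For $n\in\Z$, let $\tau_n(z)$ be the logarithm of the expansion of $\Phi^n$ along the unstable line. Then $|\tau_{n+1}-\tau_n|\leq L$ and $\tau_n/n\to\lambda$.

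A \textbf{Pesin set} is a compact set $\Lambda\subset Z$ with uniform Lyapunov charts, on which the measurable objects under discussion are continuous. Its measure can be taken arbitrarily close to $1$. We use the following standard facts (see \cite{LQ} and \cite[\S7]{CDrandom}).

\begin{enumerate}[(P1)]
\item Each leaf is the image of an injective holomorphic immersion $\phi_{a,x}\colon E_a(x)\to X$ tangent to the identity. In these parameters, the elements of $\Gamma$ and the changes of base point act by affine maps.

\item On a Pesin set the local leaves have uniform size, vary continuously, are uniformly contracted, and contain all points whose orbits stay close enough at an exponential rate. Their size decays subexponentially along typical orbits. For fixed $a$ they are disjoint or coincide, and their holonomies are absolutely continuous. A holomorphic disc which is not contained in one of them is tangent to them at only countably many points \cite[Lem.~6.4]{BLS}.

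\item There is $C=C(\Lambda)$ with the following property. If $z=(a,b,x)$ and $\Phi^nz$ are in $\Lambda$, $\delta\leq1/C$, and $d(x,y)\leq\delta/\|D_xb^n\|$, then, in local coordinates and for $0\leq k\leq n$,
\[
\|D_yb^n-D_xb^n\|\leq C\delta\|D_xb^n\|,\qquad d(b^kx,b^ky)\leq C\delta e^{-\lambda(n-k)/2}.
\]
Also $\|D_xb^n\|\asymp e^{\tau_n(z)}$. The same holds for $\Phi^{-1}$.
\end{enumerate}

Let $\eta_x$ be the law of $E_a(x)$ in $\mathbb P(T_xX)$. It satisfies
\begin{equation}\label{eq:eta}
\eta_x=\sum_f\nu(f)\,(D_xf)^{-1}_*\eta_{fx}.
\end{equation}

\begin{lem}\label{lem:directions}
\begin{enumerate}[\rm(1)]
\item No non-zero invariant measure on $\mathbb P(TX)$ has a projection absolutely continuous with respect to $\mu$. In particular $\mu(D_\Gamma)=0$.
\item For almost every $x$, the measure $\eta_x$ has no atom.
\item If $\mu$ is ergodic, there is $\delta>0$ such that $C(a,x)=\sup_{\rho>0}\rho^{-\delta}\eta_x(B(E_a(x),\rho))$ is almost surely finite and grows subexponentially along orbits.
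\end{enumerate}
\end{lem}

\begin{proof}
(1) On an ergodic component of such a measure, the growth rate of vectors is the average of $\sum_f\nu(f)\log\|Df|_E\|$. This is $0$ because $\nu$ is symmetric, whereas every vector has growth rate $\pm\lambda$. If $\mu$ charged $D_\Gamma$, the tangent lines of $D_\Gamma$ would give such a measure.

(2) By \eqref{eq:eta} and the invariance of $\mu$, the largest mass of an atom of $\eta_x$ is an invariant function, and the atoms with that mass form an equivariant finite set. This contradicts (1) unless there are none.

(3) Fix $\e$ small compared with $\lambda/L$. By (2), for $m$ large there is a set $X'$ of measure $>1-\e$ on which $\int\log\|Da^m(v)\|\,d\Prob\geq m\lambda/2$ for every unit vector $v$. For typical $x$, let $\cA'$ be the set of $a$ such that, for all $n\geq n_0$, we have $\|Da^{nm}|_{E_a(x)}\|\leq1$, and $a^{im}x\in X'$ for at least $(1-2\e)n$ indices $i<n$. Its measure tends to $1$ as $n_0\to\infty$.

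If $a\in\cA'$ and a unit vector $v$ is within $e^{-Lnm}$ of $E_a(x)$, then $\|Da^{nm}(v)\|\leq2$. By Azuma's inequality this event has probability at most $e^{-cn}$, uniformly in $v$, with $c>0$ independent of $x$ and $n_0$. So the image of $\Prob|_{\cA'}$ gives mass $O(\rho^\delta)$ to balls of radius $\rho$, and the density theorem shows that $C(a,x)<\infty$. By \eqref{eq:eta} the ratio $C(\theta a,a_0x)/C(a,x)$ is bounded above, which implies subexponential growth.
\end{proof}

\subsection{Currents}\label{par:currents}
Embed $X$ in a projective space and let $\kappa$ be the Fubini--Study form. Put $d_n=\int(b^n)^*\kappa\wedge\kappa$; it grows exponentially for almost every $b$. We use the following results of \cite[Thm.~D and \S\S5--6]{CDrandom}.

For almost every $b$, the forms $d_n^{-1}(b^n)^*\kappa$ converge to a current $T_b$ with continuous potentials, which is the only closed positive current in its class. This class belongs to the limit set of $\Gamma$. The current $b_0^*T_{\theta b}$ is proportional to $T_b$, and $[T_a]\cdot[T_b]>0$ for almost every pair. If $\mu$ is ergodic and gives no mass to algebraic subsets, $T_b$ is the Ahlfors--Nevanlinna current of almost every leaf $W_b(x)$.

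\begin{lem}\label{lem:uniform}
For almost every $b$, local potentials of $d_n^{-1}(b^n)^*\kappa$ converge uniformly to potentials of $T_b$ along a subsequence.
\end{lem}

\begin{proof}
Choose smooth representatives $\omega(\alpha)$ of the classes in $H^{1,1}(X;\R)$, linearly in $\alpha$, with $\omega([\kappa])=\kappa$. Write $f^*\omega(\alpha)=\omega(f^*\alpha)+dd^cu_{f,\alpha}$. With $\alpha_{j,n}=(b_{n-1}\circ\cdots\circ b_j)^*[\kappa]$ we get
\[
(b^n)^*\kappa=\omega(\alpha_{0,n})+dd^c\sum_{j<n}u_{b_j,\alpha_{j+1,n}}\circ b^j .
\]
Up to a bounded error, $\log\|\alpha_{j,n}\|$ is the hyperbolic distance from $[\kappa]$ to $\alpha_{j,n}$. This is a subadditive cocycle with positive drift. By \cite[Prop.~4.2]{KM}, there are $c,C>0$ and infinitely many $n$ such that $\|\alpha_{j,n}\|\leq Ce^{-cj}d_n$ for all $j\leq n$. Along these $n$, the sums divided by $d_n$ are bounded and equicontinuous.
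\end{proof}

\begin{lem}\label{lem:support}
Assume that $\vol$ is hyperbolic. For almost every $(a,b,x)$, the origin lies in the support of the measure $\phi_{a,x}^*T_b$. Moreover $\supp T_b=X$, and $W_b(x)$ is dense in $X$.
\end{lem}

\begin{proof}
By Pesin's theorem $\vol$ has countably many ergodic components, so the results above apply to it. If $\phi_{a,x}^*T_b=0$, Jensen's formula and the boundedness of the potentials give $[T_a]\cdot[T_b]=0$, which is false. So the distance from the origin to the support is finite. It is multiplied by $e^{\tau_n}$ under $\Phi^n$, hence it vanishes by recurrence. Thus almost every point lies in $\supp T_b$. Finally, the closure of a leaf contains the support of its Ahlfors--Nevanlinna current.
\end{proof}

\subsection{Interpolation along disjoint graphs}
By Harnack's inequality, a holomorphic map $g\colon\D\to\D\setminus\{0\}$ satisfies $|g|\geq|g(0)|^3$ on $\D_{1/2}$.

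\begin{lem}\label{lem:lagrange}
Consider disjoint holomorphic graphs $z_1=\psi_s(z_2)$, with $\psi_s\colon\D_R\to\D_{1/9}$ and $\psi_s(0)=s$. Assume that the real parts of the parameters $s$ fill a set of length at least $c>0$. For each $N$ one can select $N$ of these graphs with the following properties, where $C$ depends only on $c$.
\begin{enumerate}[\rm(1)]
\item Given holomorphic functions bounded by $M$ on the selected graphs, their Lagrange interpolant $Q$ in the variable $z_1$ is bounded by $C^NM$ on $\D\times\D_{R/2}$.
\item If these functions are restrictions of a holomorphic function $h$ bounded by $M'$ on $\D\times\D_r$, with $r\leq R$, then $|h-Q|\leq2M'4^{-N}$ on $\D_{1/9}\times\D_r$.
\end{enumerate}
\end{lem}

\begin{proof}
Select parameters with $|s_i-s_j|\geq c|i-j|/(2N)$. Then $\prod_{j\neq i}|s_i-s_j|\geq C^{-N}$, and Harnack's inequality gives a bound of the same form for $\prod_{j\neq i}|\psi_{s_i}-\psi_{s_j}|$ on $\D_{R/2}$. This proves (1). Assertion (2) is Hermite's remainder formula.
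\end{proof}

\section{Conditional measures and rectifiability}\label{sec:cond}

Let $\mu$ be hyperbolic and ergodic. Its leafwise measure along $W_a(x)$, read through $\phi_{a,x}$, is a Radon measure $m_{a,x}$ on $E_a(x)$. It is defined up to a scalar, it is equivariant, and its support contains $0$. There is a set of full measure in $\cA\times X$ such that two of its elements $(a,x)$, $(a,y)$ with $y\in W_a(x)$ define the same measure on the leaf. Our Pesin sets will lie above this set.

\subsection{Points, lines and planes}

\begin{pro}\label{pro:leafwise}
There is an equivariant measurable field of real subspaces $P_x\subset T_xX$, each of which is $\{0\}$, a totally real plane, or $T_xX$, with the following property. Almost surely $P_x\cap E_a(x)$ has half the dimension of $P_x$, and $m_{a,x}$ is Lebesgue measure on it.
\end{pro}

\begin{proof}
\textbf{Step 1.--} The group $H\subset\C^\times$ of homotheties preserving $m_{a,x}$ up to a scalar is closed and, by ergodicity, independent of $(a,x)$. We show that it is not discrete.

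Take $a,a',b$ independent. Put $m=m_{a,x}$ and $m'=m_{a',x}$, and let $p_b\colon E_{a'}(x)\to E_a(x)$ be the projection along $E_b(x)$. The points $\Phi^n(a,b,x)$ and $\Phi^n(a',b,x)$ have the same last two coordinates, and their first coordinates share $n$ letters. So their distance tends to $0$. When both lie in a Pesin set $\Lambda$, their leafwise measures are therefore close, and the projection between their unstable lines is close to the identity.

Use a rotation invariant metric on Radon measures modulo scalars, and write $c\cdot m$ for the image of $m$ under a homothety. By equivariance,
\begin{equation}\label{eq:lusin}
\dist\big(e^t\cdot m,\ e^t\cdot(p_b)_*m'\big)\to0
\end{equation}
as $t\to\infty$ while staying within distance $L$ of $\tau_n(a,b,x)$ for such times $n$. For these $t$, the measure $e^t\cdot m$ stays in a compact set of measures whose stabilizer is $H$. These $t$ have lower density close to $1$ if $\Lambda$ is large.

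Take a fourth independent sequence $b'$. Then $p_{b'}=c\,p_b$, where $c$ is a cross-ratio of the four lines. Apply \eqref{eq:lusin} to $b$ and $b'$ along a common sequence $t\to\infty$. A limit of $e^t\cdot m$ is invariant under $c$, so $c\in H$. By Lemma~\ref{lem:directions} the law of $c$ has no atom, hence $H$ is not discrete.

\smallskip
\textbf{Step 2.--} For $m$-almost every $w$, the measure $m$ is also preserved up to scalars by the homotheties of center $w$ and ratio in $H$. Taking commutators, it is invariant under translation by $(1-c)(1-c')w$ for $c,c'\in H$.

Let $V$ be the identity component of the group of translations preserving $m$. It is an $H$-invariant real subspace. It contains the vectors above when $c,c'$ are in the identity component of $H$. If $V=\{0\}$, then $m$ is a Dirac mass. If $V$ is a line, then $H\subset\R^\times$, so almost every $w$ lies in $V$. In all cases $m$ is Lebesgue measure on $V$, and $\dim V$ is constant by ergodicity.

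\smallskip
\textbf{Step 3.--} Suppose that $V$ is a line $\ell_a(x)$. Then \eqref{eq:lusin} gives $p_b(\ell_{a'})=\ell_a$, and similarly after permuting $a,a',b$. If $v\in\ell_a$, its projection to $E_b$ along $E_{a'}$ thus lies in $\ell_b$ and in $\ell_a\oplus\ell_{a'}$. So $P_x=\ell_a\oplus\ell_{a'}$ contains almost every $\ell_b$, and it does not depend on $a,a'$.
\end{proof}

\subsection{Secants}

\begin{pro}\label{pro:secants}
Assume that $P_x\neq T_xX$. There are compact sets $K$ of measure arbitrarily close to $1$, on which $P$ is continuous, with the following property. If $x_i\neq y_i$ are points of $K$ converging to $x$, every limit $v$ of the directions of $y_i-x_i$ lies in $P_x$. In particular, if $P_x=\{0\}$ then $\mu$ is the average on a finite orbit.
\end{pro}

\begin{proof}
Let $\Lambda$ be a Pesin set of measure $>1-\e$. We may assume that, above its projection to $X$, the measures $\eta_x$ give mass $\leq1/10$ to all balls of some radius $\vartheta>0$. Let $\Lambda'$ be the set of $(a,b,x)\in\Lambda$ such that $\Prob\{b':(a,b',x)\in\Lambda\}\geq9/10$. Its measure is at least $1-11\e$.

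\smallskip
\textbf{Step 1: a maximal inequality.--} On $Z\times\R$ let $\widetilde\Phi(z,s)=(\Phi z,s-\tau_1(z))$. The quotient has finite measure, since $\{\sup_{n\leq0}\tau_n<s\leq\tau_1\}$ is a fundamental domain. For a bounded $\widetilde\Phi$-invariant function $h$, the ergodic theorem shows that $T^{-1}\int_0^Th(z,s)\,ds$ tends almost surely to the mean $\langle h\rangle$ of $h$ on the quotient.

Put $g(z,s)=1$ if there is $n\in\Z$ with $|\tau_n(z)-s|\leq L+2$ and $\Phi^nz\notin\Lambda$, and $g=0$ otherwise. Then $g$ is invariant and $\langle g\rangle\leq2(L+2)\e/\lambda$. Let $\bar g(a,x,s)$ be the integral of $g$ in $b$, and set $g^*=\sup_{k\in\Z}\bar g\circ\widetilde\Phi^k$.

The functions $\bar g\circ\widetilde\Phi^k$ are the conditional expectations of $g$ for an increasing filtration. For $|k|\leq k_0$, its atoms have diameter at most $4Lk_0$ in the variable $s$. Apply Doob's inequality on the union of the coarsest atoms meeting $Z\times[0,T]$, and let $T\to\infty$ and then $k_0\to\infty$. This gives $\langle\mathbf 1_{\{g^*>1/10\}}\rangle\leq10\langle g\rangle$.

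Let $Z'\subset\Lambda$ be a set of measure $>1-2\e$ on which three limits are uniform: the density of $\{s\geq0:g^*(z,s)>1/10\}$, the density of $\{k\geq0:\Phi^{-k}z\notin\Lambda'\}$, and $\tau_n/n\to\lambda$ as $n\to\pm\infty$. Let $K$ be a large compact set of points $x$ whose fiber in $Z'$ has measure $>9/10$.

\smallskip
\textbf{Step 2: choice of a path.--} Suppose that $v\notin P_x$. The relation $v\in P_x+E$ holds for at most one complexified line $E$ of $P_x$, and for exactly one complex line if $P_x=\{0\}$. The fibers of $Z'$ over $x_i$ and $y_i$ have a common part of measure $>8/10$. After passing to a subsequence, we thus find $(a,b)$ such that $z=(a,b,x_i)$ and $z'=(a,b,y_i)$ are in $Z'$ for all $i$, and
\begin{equation}\label{eq:nonreal}
v\notin P_x+E_a(x).
\end{equation}

Fix a small $\delta>0$ and put $T=\log(\delta/d(x_i,y_i))$. For $s\in[0,T/2]$, let $k(s)$ be the first $k\geq0$ with $T+2\tau_{-k}(z)\leq s$. Each value of $k$ is taken on an interval of length at most $2L$. If $\e$ is small and $i$ is large, we can therefore choose $s$, and $k=k(s)$, so that
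\[
g^*(z,s)\leq\tfrac1{10},\qquad g^*(z',s)\leq\tfrac1{10},\qquad \Phi^{-k}z\in\Lambda',\qquad\Phi^{-k}z'\in\Lambda' .
\]
Since $\|Da^k\|\leq Ce^{T/2}$, (P3) shows that $u=a^ky_i-a^kx_i$ tends to $0$, and that $u$ agrees with $D_{x_i}a^k(y_i-x_i)$ up to a relative error $o(1)$. By \eqref{eq:nonreal}, $u$ is asymptotic to a vector of the line $E=Da^k(E_b(x_i))$ which makes a definite angle with $P\cap E$ (when $P\neq\{0\}$). Also $|u|\asymp\delta e^{-T-\tau_{-k}(z)}$.

Moreover $\tau_{-k}(z')-\tau_{-k}(z)\to0$. Indeed, as $\Gamma$ preserves $|\Omega|$, this quantity is determined by the expansions of $Da^k$ along $E_b$ and by the angles between stable and unstable lines at times $0$ and $-k$. The expansions at $x_i$ and $y_i$ are equivalent by (P3), and the angles are continuous on $\Lambda$.

Put $t=s-\tau_{-k}(z)$ and $t'=s-\tau_{-k}(z')$. Choose a new sequence $b'$ such that the points $z_1=(\theta^ka,b',a^kx_i)$ and $z_1'=(\theta^ka,b',a^ky_i)$ satisfy
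\[
g(z_1,t)=0,\qquad g(z_1',t')=0,\qquad z_1\in\Lambda,\qquad \angle(E_{b'}(a^kx_i),E)\geq\vartheta .
\]
Each of these four conditions has probability at least $9/10$. Let $j$ be the first time with $\tau_j(z_1)\geq t$; it tends to infinity with $i$. Then $\Phi^jz_1\in\Lambda$. Since $t-\tau_{-k}(z)=T+O(1)$, we have $|u|\,\|Db'^j\|\asymp\delta$, with constants independent of $\delta$. If $\delta$ is small, (P3) and the continuity of the unstable line at $\Phi^{-k}z,\Phi^{-k}z'\in\Lambda$ give $|\tau_j(z_1')-\tau_j(z_1)|\leq1$. Hence $\Phi^jz_1'\in\Lambda$ too.

\smallskip
\textbf{Step 3: the limit.--} Extract limits $(a_\infty,b_\infty,x_\infty)$ and $(a_\infty,b_\infty,y_\infty)$ in $\Lambda$ of $\Phi^jz_1$ and $\Phi^jz_1'$. By (P3) and (P2), $y_\infty=\phi_{a_\infty,x_\infty}(w)$ with $w=w_0+O(\delta^2)$, where $w_0$ is the limit of $Db'^j(u)$. So $|w_0|\asymp\delta$.

When $P$ is a plane, the projection from $E$ to $E_{\theta^ka}$ along $E_{b'}$ is complex linear and respects $P$, because the three lines are complexified lines of $P$. So does $Db'^j$. Thus in both cases $\dist(w_0,P)\geq c\delta$, with $c>0$ independent of $\delta$, and $w\notin P$ if $\delta$ is small. But both limit points are in $\Lambda$, so $w\in\supp m_{a_\infty,x_\infty}\subset P$. This is a contradiction.
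\end{proof}

\section{Germs of real structures}\label{sec:germ}

In this section $P_x$ is a totally real plane. The \textbf{real leaf} $\gamma_{a,x}=\phi_{a,x}(P_x\cap E_a(x))$ is the fixed set of an antiholomorphic reflection of $W_a(x)$. A formal or convergent antiholomorphic germ at $x$ is \textbf{adapted} if it fixes $\gamma_{c,x}$ pointwise for almost every $c$.

These curves have infinitely many tangent directions, so an adapted germ is unique, and so is each of its jets. It is an involution, and it depends equivariantly on $x$. By ergodicity, it exists almost everywhere as soon as it exists on a set of positive measure. Since leafwise measures are Lebesgue measures, almost every point of a measurable set is a density point of it along almost every real leaf.

\subsection{The formal germ}

\begin{lem}\label{lem:formal}
Almost every $x$ has an adapted formal germ. There is a compact set $G$ with $\mu(G)>9/10$ such that, for almost every $x\in G$ and every $N$, the $N$-jet of this germ moves the points $y\in G$ by $O(d(x,y)^N)$.
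\end{lem}

\begin{proof}
Take $K$ from Proposition~\ref{pro:secants} and a Pesin set $\Lambda$. Choose a typical pair $(a,b)$ for which $G_0=\{x\in K:(a,b,x)\in\Lambda\}$ has measure $>0.99$. Choose compact sets $G\subset G_1\subset G_0$ such that the density of $G_0$ at points of $G_1$, and of $G_1$ at points of $G$, tends uniformly to $1$ along both $\gamma_a$ and $\gamma_b$. Let $x\in G$ be a density point of $G$ along $\gamma_{b,x}$.

Take coordinates $z=\xi+i\zeta$ centered at $x$, with $P_x=\R^2$, in which $\gamma_{b,x}$ is tangent to the $\xi_1$-axis and $\gamma_{a,x}$ to the $\xi_2$-axis. Fix $N$. We work at a scale $r\to0$ and put $\delta=r^{N+1}$. A \emph{horizontal} is a real $b$-leaf through a point of $G_1$ at distance $O(r)$ from $x$. It is a graph over $\xi_1$, with slope $o(1)$ and bounded higher derivatives. A \emph{vertical} is a real $a$-leaf through a point of $G\cap B(x,r)$.

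\smallskip
\textbf{Step 1.--} \emph{For two horizontals there is $d\in\R$ such that, for $|\xi_1|\leq10r$, their difference is $(0,d)+o(d)+O(\delta)$.}

The complex leaves are graphs $z_2=\psi(z_1)$ and $z_2=\tilde\psi(z_1)$ over a fixed disc, disjoint or equal. By Harnack's inequality, on $\D_{20r}$ either $|\psi-\tilde\psi|\leq\delta$, or $\psi-\tilde\psi=(1+o(1))d_0$ for a constant $d_0$. For a proportion $1-o(1)$ of the abscissas $\xi_1$, both real leaves are in $K$. Their difference $\Delta z$ then satisfies $|\Delta\zeta|=o(|\Delta\xi_2|)$, while $\Delta z_2=(\psi-\tilde\psi)(z_1)+o(|\Delta\zeta_1|)$. This proves the claim at those abscissas. Interpolating at $N+1$ well spaced ones proves it everywhere.

\smallskip
\textbf{Step 2.--} Project to the $\xi$-plane. Say that a horizontal $H$ \emph{crosses a vertical $V$ well} if their projections meet within $O(\delta)$ of a point of $G_1\cap V$. In that case, comparing $H$ with the horizontal through that point, Step~1 shows that the heights $\zeta$ of $H$ and $V$ differ by $O(\delta)$ at the crossing.

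\emph{Given $N+2$ verticals, there are $N+1$ horizontals crossing all of them well, at ordinates $(j/N+o(1))r$ for $0\leq j\leq N$.} Indeed, consider the horizontals through the points of $G_1$ on the first vertical. By Step~1, sliding along them to another vertical $V$ changes distances by a factor $1+o(1)$, up to an error $O(\delta)$. So a $C\delta$-separated family of bad crossings gives disjoint arcs of length $\asymp\delta$ in $V\setminus G_1$. The latter set has length $o(r)$, hence so has the set of starting points of bad crossings.

\smallskip
\textbf{Step 3.--} Choose verticals $V_0,\dots,V_N$ at abscissas $(i/(2N)+o(1))r$, and on each the points of ordinates $jr/N$. Let $p_r=\sum_{i,j\leq N}p_{ij}\xi_1^i\xi_2^j$ interpolate $\zeta$ at these points. Put
\[
B_r=\max_{i+j\leq N}|p_{ij}|,\qquad M_r=r^{-N-1/2}\max_{i+j>N}|p_{ij}|\,r^{i+j}.
\]
After rescaling by $r$, horizontals and verticals tend in $C^{N+1}$ to lines parallel to the axes, on which $p_r$ has degree at most $N$. So, along any of them, $r^{N+1}$ times the derivative of order $N+1$ of $\zeta-p_r(\xi)$ is bounded by
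\[
\e_r=C(1+B_r)\,r^{N+1}+o(1)\,M_r\,r^{N+1/2}.
\]
One-variable interpolation gives $\zeta-p_r=O(\e_r)$ on each $V_i$. If $V$ is any vertical, the same bound follows on the horizontals given by Step~2 for $V_0,\dots,V_N,V$, and then on $V$.

In particular $p_{r/2}-p_r=O(\e_r)$ at the nodes defining $p_{r/2}$. So its coefficient of index $(i,j)$ is $O(\e_rr^{-i-j})$, and
\[
M_{r/2}\leq(2^{-1/2}+o(1))M_r+Cr^{1/2}(1+B_r),\qquad B_{r/2}\leq B_r+Cr^{1/2}(1+B_r+M_r).
\]
Along dyadic scales, $B_r+M_r$ is therefore bounded, and $\e_r=O(r^{N+1/2})$. The coefficients of degree at most $N$ converge to those of a polynomial $q$, and $\zeta-q(\xi)=O(|\xi|^{N+1/2})$ on $G$.

\smallskip
The reflection in the analytic surface $\{\zeta=q(\xi)\}$ thus moves the points $y\in G$ by $O(d(x,y)^{N+1/2})$. For almost every $x\in G$ and almost every $c$, the set $G$ accumulates at $x$ along $\gamma_{c,x}$. So this reflection fixes $\gamma_{c,x}$ to order $N$. By uniqueness, the $N$-jets obtained in this way are compatible.
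\end{proof}

\subsection{Convergence}

\begin{lem}\label{lem:convergent}
For almost every $x$, the adapted germ $\sigma_x$ converges.
\end{lem}

\begin{proof}
Let $\e$ be small and let $x$ be typical. Choose $\cA_0\subset\cA$ of measure $p>0$ on which the following hold uniformly. The germ fixes $\gamma_{c,x}$. The local leaves are graphs $z_2=\psi_c(z_1)$ of small slope over $\D_{r_0}$, and $c^n$ contracts them by $Ce^{-\lambda n/2}$. At time $n$ the local leaf has size at least $e^{-\e n}/C$, and the constant of Lemma~\ref{lem:directions}(3) is at most $Ce^{\e n}$.

We construct a binary tree of subsets of $\cA_0$. Put $n_k=n_0+mk$, with $n_0$ and $m$ large. A set of level $k$ will lie in a cylinder of length $n=n_k$, and have conditional measure at least $p4^{-k}$ in it. Given such a set, the directions $E_{\theta^nc}(c^nx)$ lie on the circle of complexified lines of $P_{c^nx}$. Cut this circle into four arcs, each carrying a quarter of the set. By Lemma~\ref{lem:directions}(3), each arc has diameter at least $e^{-\lambda n/10}$. Keep two opposite arcs. For each of them, pass to a cylinder of length $n_{k+1}$ in which the conditional measure is at least the average. This defines the two children.

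If $c$ and $c'$ separate at level $k$, their leaves cross at time $n=n_k$ with an angle $\gtrsim e^{-\lambda n/10}$. They have no other intersection within distance $Ce^{-\lambda n/2}$. Hence $(\psi_c-\psi_{c'})/z_1$ does not vanish on $\D_{r_0}$. Its modulus is at least $e^{-Cn_k}$ at the origin, and so, with a larger $C$, on $\D_{r_0/2}$.

Pick one sequence in each of the $N=2^k$ sets of level $k$. Since $\sum_l2^{k-l}n_l=O(N)$, for each chosen $c$ we get
\[
\prod_{c'\neq c}|\psi_c-\psi_{c'}|\geq C^{-N}\quad\text{on }\{|z_1|=r_0/2\}.
\]
Let $\hat h$ be the formal holomorphic map whose complex conjugate is the adapted germ. On each leaf it restricts to a convergent, uniformly bounded map, given by the reflection of the leaf. Let $Q$ be the Lagrange interpolant of these $N$ maps in the variable $z_2$. It is holomorphic for $z_1\neq0$, and bounded by $C^N$ for $|z_1|=r_0/2$ and $|z_2|\leq1$.

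Now $Q$ is also the remainder in the formal Weierstrass division of $\hat h$ by $\prod(z_2-\psi_c(z_1))$. So it has no pole at $z_1=0$, and it agrees with $\hat h$ in degrees $<N$. By Cauchy's estimates, the coefficients of $\hat h$ of degree between $N/2$ and $N-1$ are at most $C^N$.
\end{proof}

\subsection{Continuation along leaves}

\begin{lem}\label{lem:coherent}
For almost every $(b,x)$ and almost every $y\in\gamma_{b,x}$ near $x$, the germ of $\sigma_x$ at $y$ is $\sigma_y$. The germ $\sigma_x$ continues antiholomorphically along the whole leaf $W_b(x)$, and it preserves $\vol$.
\end{lem}

\begin{proof}
Choose $G'\subset G$ of measure $>9/10$ such that, for $x\in G'$, the germ $\sigma_x$ is defined on $B(x,r_0)$ and
\[
d(\sigma_xy,y)\leq C_N\,d(x,y)^N\qquad\text{for all }N\text{ and all }y\in G\cap B(x,r_0).
\]
For typical $a,b,x,y$, there are infinitely many $n$ such that $b^nx\in G'$ and $\Phi^n(a,b,y)$ lies in a Pesin set on which $G$ has uniformly large density along the real unstable leaf. For such $n$, pick $y_n\in\gamma_{a,y}$ with $b^ny_n\in G$ and $d(b^ny_n,b^ny)\asymp e^{-2Ln}$. Then $y_n\to y$ and $d(y_n,y)\gtrsim e^{-3Ln}$.

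The identity $b^n\circ\sigma_x=\sigma_{b^nx}\circ b^n$ continues along the real leaves from $x$ to $y$ to $y_n$. So $d(\sigma_xy_n,y_n)\leq C_N'e^{Ln-N\lambda n/2}$ for every $N$. By analyticity $\sigma_x$ fixes $\gamma_{a,y}$ near $y$. As this holds for almost every $a$, its germ at $y$ is adapted.

For the second assertion, note that $b^n$ eventually maps any compact disc of the leaf into $B(b^nx,r_0)$, and that $b^nx\in G'$ infinitely often.

Finally, write $\overline{\sigma_x^*\Omega}=J\Omega$, with $J$ holomorphic. At a point $y$ as above, $J(y)$ has modulus $1$ and depends only on the real line $\Omega(\wedge^2P_y)\subset\C$. Since $X$ is projective, $\Gamma$ acts on $\C\Omega$ through a finite group. So, by ergodicity, this line takes finitely many values. Hence $J$ is constant on almost every real leaf through $x$, and therefore constant.
\end{proof}

\section{Grids and the volume}\label{sec:vol}

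From now on $\vol$ is hyperbolic. Fix a Pesin set $\Lambda$ for $\vol$ and a typical pair $(a,b)$ such that $G=\{x:(a,b,x)\in\Lambda\}$ has volume $>0.95$. For $x\in G$, take coordinates, depending continuously on $x$, whose axes are $W_b(x)$ and $W_a(x)$ with their affine parameters. The \textbf{grid} at $x$ consists of the local $a$-leaves through the points of $G$ on the first axis and the local $b$-leaves through the points of $G$ on the second. On $\D_r^2$ their slopes tend uniformly to $0$ with $r$.

Let $G_1\subset G$ be a compact set of volume $>0.9$ on which the density of $G$ along both axes tends uniformly to $1$.

\subsection{Entire curves meet the grid}

\begin{lem}\label{lem:cross}
Let $x\in G_1$ and let $r$ be small. Let $\phi\colon\C\to X$ be non-constant, with $\phi(0)\in\D_{r/10}^2$, and let $O$ be the component of $0$ in $\phi^{-1}(\D_r^2)$. Then $\phi(O)$ meets a set of grid leaves of positive measure.
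\end{lem}

\begin{proof}
Rescale by $r$. Write the two families as $z_1=\psi_s(z_2)$ and $z_2=\chi_s(z_1)$, for $s$ in subsets of $\D$ of almost full measure, and put
\[
u(z)=\frac1\pi\int\log|z_1-\psi_s(z_2)|\,ds+\frac1\pi\int\log|z_2-\chi_s(z_1)|\,ds .
\]
By Harnack's inequality, $|\psi_s-\psi_{s'}|\geq c|s-s'|^3$, and likewise for $\chi$. So the integrands are uniformly integrable. As $r\to0$, the function $u$ converges uniformly on $\overline\D^2$ to $(|z_1|^2+|z_2|^2)/2-1$.

If the conclusion fails, $u\circ\phi$ is bounded and harmonic on $O$. The boundary of $O$ is not polar, since $O$ carries a non-constant bounded holomorphic function. The minimum principle gives $u(\phi(0))\geq-\frac12-o(1)$, whereas $u(\phi(0))\leq-0.99+o(1)$.
\end{proof}

\begin{pro}\label{pro:ergodic}
The volume is ergodic.
\end{pro}

\begin{proof}
Let $A$ be an invariant set of positive volume. By Hopf's argument, for almost every $c$ there is a null set outside which $A$ is a union of $c$-leaves. We may assume that $A\cap G_1$ contains a typical point $x$. Then almost every leaf of the grid at $x$ lies almost entirely in $A$.

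A typical leaf $W_c(y)$ is dense by Lemma~\ref{lem:support}, so it meets a positive measure set of grid leaves by Lemma~\ref{lem:cross}. By (P2), it does so along a subset of positive area, almost all of whose points are in $A$. Thus $y\in A$.
\end{proof}

\subsection{A Hartogs lemma}

\begin{lem}\label{lem:hartogs}
For every small $r>0$ there is $r'>0$ with the following property. Let $x\in G$, and let $A$ be a set of points of $G$ on the two axes, with density at least $1/2$ in each disc $\D_\rho$, $\rho\leq r$, of each axis. Let $h$ be a germ of holomorphic map at $x$ with values in $\C^N$. Assume that, whenever $h$ extends to a bidisc $\Delta\subset\D_r^2$ centered at $x$, for almost every $s\in A\cap\Delta$ its restriction to the grid leaf through $s$ continues holomorphically over $\D_r$. Then $h$ extends to $\D_{r'}^2$.
\end{lem}

\begin{proof}
Let $R$ be a large absolute constant. Suppose that $h$ is holomorphic near the closure of $\D_\rho\times\D_{\rho'}$, where $10^{-4}\leq\rho/\rho'\leq10^4$ and $\max(\rho,R\rho')\leq r$. Rescale this bidisc to $\D^2$. If $r$ is small, the leaves $z_1=\psi_s(z_2)$ with $|s|\leq1/10$ stay in $\{|z_1|<1/9\}$ over $\D_R$. Keep a set of such $s\in A$, of density at least $1/4$, on whose leaves the continuations of $h$ are uniformly bounded.

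Let $Q_n$ be the interpolant of Lemma~\ref{lem:lagrange} with $n$ leaves. Then $Q_{n+1}-Q_n$ is $O(C^n)$ on $\D\times\D_{R/2}$, with $C$ absolute, and $O(4^{-n})$ on $\D_{1/9}\times\D$. If $R$ is large enough, the three circles theorem shows that $Q_n$ converges on $\D_{1/9}\times\D_{200}$.

So $h$ extends to a neighborhood of the closure of $\D_{\rho/10}\times\D_{100\rho'}$. Applying this step in the two directions successively, we pass from $\D_\rho^2$ to $\D_{10\rho}^2$. This can be repeated as long as $\rho\leq r/(100R)$.
\end{proof}

\section{The germ respects the stable manifolds}\label{sec:count}

Let $\mu$ be as in Section~\ref{sec:germ}, and let $x_0$ be a $\mu$-typical point. We view the germs $\sigma_x$ as holomorphic maps to the conjugate surface $\overline X$, on which we use the same notation as on $X$.

Let $S$ be the set of all germs obtained by meromorphic continuation from the germs $\sigma_{fx_0}$, $f\in\Gamma$. It is a complex surface with countably many components, each second countable. It comes with a local biholomorphism $\pi\colon S\to X$ and a meromorphic map $\sigma\colon S\dashrightarrow\overline X$. The group $\Gamma$ acts on $S$, and both maps are equivariant.

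By Levi's extension theorem, $S$ is locally pseudoconvex over $X$. So the components of the preimage under $\pi$ of a Stein open set are Stein \cite{DG}. Let $S^\circ$ be the complement of the discrete indeterminacy set of $\sigma$. By Lemma~\ref{lem:coherent}, $\sigma$ is a volume preserving local biholomorphism on $S^\circ$.

\subsection{Counting sections}
We need the following case of the Ohsawa--Takegoshi--Manivel theorem \cite{Demailly}. Let $M$ be a Stein surface with a non-vanishing holomorphic $2$-form, which we use to measure volumes and Jacobians. Let $L_1,L_2$ be Hermitian line bundles with semipositive curvature. Let $s=(s_1,s_2)$ be a section of $L_1\oplus L_2$ which is transverse to zero, with $|s|\leq e^{-1}$. Then any finitely supported family of values on $s^{-1}(0)$ extends to a holomorphic section $h$ of $\mathcal L=(L_1\otimes L_2)^{3}$ with
\begin{equation}\label{eq:OT}
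\int_M|h|^2\leq C\sum_{y\in s^{-1}(0)}\frac{|h(y)|^2}{|ds_1\wedge ds_2(y)|^2},
\end{equation}
where $C$ is an absolute constant.

\begin{pro}\label{pro:wedge}
For almost every $b$, we have $\pi^*T_b\wedge\sigma^*T_b=0$ on $S^\circ$.
\end{pro}

\begin{proof}
We may assume that $S$ is connected and contains a typical germ $\sigma_x$. Removing from $S$ the preimages of hyperplane sections under $\pi$ and $\sigma$ gives a Stein surface $M\subset S^\circ$. Suppose that the measure is not zero. For a suitable choice of hyperplanes, it charges an open set $V_1\Subset M$. Let $n\to\infty$ along the subsequence of Lemma~\ref{lem:uniform}, and write $d=d_n$. Then
\begin{equation}\label{eq:mass}
\int_{V_1}(b^n\pi)^*\kappa\wedge(b^n\sigma)^*\kappa\geq cd^2 .
\end{equation}
Let $L_1$ and $L_2$ be the pull-backs of $\mathcal O(1)$ by $b^n\pi$ and $b^n\sigma$. The curvature of $\mathcal L$ has local potentials of size $O(d)$ on $S^\circ$.

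\smallskip
\textbf{Step 1: many sections.--} Let $t_i$ be the homogeneous coordinates. On the region where $|t_i|$ is maximal, $\kappa$ is bounded by a multiple of $\sum_j\sqrt{-1}\,d(t_j/t_i)\wedge\overline{d(t_j/t_i)}$. By \eqref{eq:mass}, there is a map
\[
\Psi=\big((t_j/t_i)\circ b^n\pi,\ (t_l/t_k)\circ b^n\sigma\big)
\]
with $\int|\mathrm{Jac}\,\Psi|^2\geq c'd^2$ on the part of $V_1$ where the two denominators are maximal. This part is mapped into $\overline\D^2$, and the points where $|\mathrm{Jac}\,\Psi|\leq1$ contribute $O(1)$ to the integral. So some value of $\Psi$ has at least $c_1d^2$ preimages there with $|\mathrm{Jac}\,\Psi|>1$.

This value defines two linear forms, hence a section $s$ of $L_1\oplus L_2$. After normalizing and perturbing the linear forms slightly, $s$ satisfies the hypotheses of \eqref{eq:OT}, and $|ds_1\wedge ds_2|\geq c''$ at $\lceil c_1d^2\rceil$ zeros in $V_1$. Taking extensions of minimal norm from these points, we get a space $\mathcal E$ of sections of $\mathcal L$ such that
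\[
\dim\mathcal E\geq c_1d^2,\qquad \sup_{V_1}|h|\geq c/d\quad\text{for all }h\in\mathcal E\text{ with }\|h\|_{L^2}=1 .
\]
Being square integrable, these sections extend to $S^\circ$. On a compact subset of $S^\circ$, the maps $b^n\pi$ and $b^n\sigma$ are $O(e^{Ln})$-Lipschitz. So the mean value inequality gives, for $h$ of norm $1$,
\begin{equation}\label{eq:sup}
|h|=O(e^{2Ln})=e^{o(d)}\quad\text{on compact subsets of }S^\circ .
\end{equation}
Locally, $d^{-1}\log|h|$ is plurisubharmonic up to a uniformly bounded function. By compactness of plurisubharmonic functions and connectedness of $S^\circ$, for each non-empty open set $V'$ there is thus a constant $C_1$ such that
\begin{equation}\label{eq:lower}
\sup_{V'}|h|\geq e^{-C_1d}\qquad\text{for all large }n\text{ and all }h\in\mathcal E\text{ of norm }1 .
\end{equation}

\smallskip
\textbf{Step 2: few sections.--} Take a typical $a$. By Lemma~\ref{lem:coherent}, for almost every $y\in\gamma_{a,x}$ near $x$, the leaf $W_b(y)$ lifts to $S^\circ$ through the sheet of $\sigma_x$, and $\sigma$ restricts on it to the reflection of the leaf. By Egorov's theorem we may keep a set of such $y$, of positive length and in a Pesin set, such that for every $R$ the lifts of the discs $\phi_{b,y}(\D_R)$ lie in a compact subset of $S^\circ$.

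Choose a small bidisc $V\simeq\D^2$ in $S^\circ$ in which a positive length of these leaves are graphs as in Lemma~\ref{lem:lagrange}, contained in the discs $\phi_{b,y}(\D)$. Put $V'=\D_{1/9}\times\D_{1/2}$. On $V$, the bundle $\mathcal L$ has a holomorphic frame with norm between $e^{-C_2d}$ and $e^{C_2d}$.

Let $N=\lceil C_3d\rceil$ and $k=\lfloor c_1d/(2C_3)\rfloor$, and select $N$ leaves by Lemma~\ref{lem:lagrange}. Since $Nk<\dim\mathcal E$, some $h\in\mathcal E$ of norm $1$ vanishes to order $k$ at $y$ along each of them.

Fix $R$. Both $b^n\pi$ and $b^n\sigma$ shrink the lift of $\phi_{b,y}(\D_R)$ uniformly to a point. So, for large $n$, the bundle $\mathcal L$ has a frame of norm between $1/2$ and $2$ on this disc. By \eqref{eq:sup} and the Schwarz lemma, $|h|\leq e^{o(d)}R^{-k}$ on the selected graphs. Lemma~\ref{lem:lagrange} then gives
\[
\sup_{V'}|h|\leq e^{2C_2d+o(d)}\big(C^NR^{-k}+4^{-N}\big).
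\]
The constants $C,C_1,C_2,c_1$ depend neither on $C_3$ nor on $R$. Choosing first $C_3$ and then $R$ large, we contradict \eqref{eq:lower}.
\end{proof}

\subsection{Stable directions}
On $S$, ``almost every'' refers to $\pi^*\vol$. For almost every $y$, both $\pi(y)$ and $\sigma(y)$ are typical for $\vol$.

\begin{lem}\label{lem:match}
For almost every $(b,y)\in\cA\times S$, the differential $D\sigma\circ(D\pi)^{-1}$ maps $E_b(\pi y)$ to $E_b(\sigma y)$.
\end{lem}

\begin{proof}
Take a typical $a$, and put $z=(a,b,\pi y)$ and $z'=(a,b,\sigma y)$. Let $\Lambda$ be a large Pesin set containing $z$ and $z'$. We may assume that on $\Lambda$ the potentials of $T_b$ vary continuously for the uniform norm, and that the first assertion of Lemma~\ref{lem:support} holds.

The numbers $t$ within distance $L$ of some $\tau_n(z)$ with $\Phi^nz\in\Lambda$ have lower density $>1/2$, and likewise for $z'$. So there are $t\to\infty$ and $n,n'$ with $\Phi^nz,\Phi^{n'}z'\in\Lambda$ and $\tau_n(z),\tau_{n'}(z')=t+O(1)$. In a chart at $y$, consider the maps
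\[
v\longmapsto b^n\pi(y+e^{-t}v),\qquad v\longmapsto b^{n'}\sigma(y+e^{-t}v).
\]
By (P3), along a subsequence they converge on a fixed ball to submersions $\psi$ and $\psi'$ onto pieces of unstable leaves. The kernels of $d\psi$ and $d\psi'$ at $0$ are the pull-backs of $E_b(\pi y)$ and $E_b(\sigma y)$.

The pull-backs of $T_{\theta^nb}$ and $T_{\theta^{n'}b}$ by these maps have zero wedge product, by Proposition~\ref{pro:wedge}. Their potentials converge uniformly. Hence $\psi^*m\wedge\psi'^*m'=0$, where $m$ and $m'$ are measures on the two unstable leaves whose supports contain $\psi(0)$ and $\psi'(0)$. This is impossible if $(\psi,\psi')$ is a local biholomorphism. So the two kernels coincide.
\end{proof}

The conformal barycenter \cite{DE} of the non-atomic measure $\eta_x$ is a Hermitian norm on $T_xX$, up to scale. Normalize it with $|\Omega|$, and call it $|\cdot|_*$. It depends measurably on $x$. By Lemma~\ref{lem:match}, $D\sigma\circ(D\pi)^{-1}$ maps $\eta_{\pi y}$ to $\eta_{\sigma y}$. As it preserves the volume, it is almost everywhere an isometry for these norms.

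\begin{lem}\label{lem:affine}
For almost every $(b,y)$, near $y$ the map $\sigma$ sends the lift of $W_b(\pi y)$ to $W_b(\sigma y)$, and it is linear in the parameters of {\rm(P1)}.
\end{lem}

\begin{proof}
By absolute continuity, Lemma~\ref{lem:match} holds at almost every point of the lifted local leaf. The image of this disc is thus tangent to the local leaves of some Pesin set at uncountably many points. By (P2) it lies in a leaf.

Write $\phi=\phi_{b,\pi y}$ and $\tilde\phi=\phi_{b,\sigma y}$, so that $\sigma\circ\pi^{-1}\circ\phi=\tilde\phi\circ h$ near $0$. For $w=0$ and for almost every small $w$, the isometry property at the iterates gives
\[
|(b^n\phi)'(w)|_*=|h'(w)|\;|(b^n\tilde\phi)'(h(w))|_*\qquad\text{for all }n .
\]
By Proposition~\ref{pro:ergodic}, the orbits of $\phi(0)$, $\phi(w)$, $\tilde\phi(0)$ and $\tilde\phi(h(w))$ visit simultaneously, and infinitely often, a large Pesin set on which $|\cdot|_*$ is continuous. Along these times, $|(b^n\phi)'(w)|_*/|(b^n\phi)'(0)|_*\to1$ by (P1), and similarly for $\tilde\phi$. Hence $|h'(w)|=|h'(0)|$ almost everywhere, and $h$ is linear.
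\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

We keep the notation of Sections~\ref{sec:vol} and~\ref{sec:count}, and we assume that $|\cdot|_*$ is continuous on $G$. Since $S$ is second countable, null subsets of $S$ project to null subsets of $X$. The latter meet almost every leaf in a null set.

\subsection{Lifting the leaves}
Call a leaf \textbf{complete} if it lifts to $S$ through every point of $S$ lying over it.

\begin{lem}\label{lem:complete}
For almost every $c$, almost every $c$-leaf is complete.
\end{lem}

\begin{proof}
We first find $r'>0$ such that, for almost every $y$ with $\pi y,\sigma y\in G_1$, the sheet of $S$ through $y$ covers the bidisc $\D_{r'}^2$ at $\pi y$. Embed the complement of a hyperplane section, at a definite distance from $\sigma y$, as a closed submanifold of $\C^N$. Let $h$ be the germ $\sigma\circ\pi^{-1}$ at $y$, read in $\C^N$. Any extension of $h$ to a bidisc defines a section of $\pi$.

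By Lemma~\ref{lem:affine}, $h$ is given on each axis by a linear map between leaves. Its ratio is bounded above and below, since it is an isometry for $|\cdot|_*$. Let $A$ be the set of points of $G$ on the axes that these linear maps send into $G$. It has density at least $1/2$ at all scales below a uniform $r$. At almost every $s\in A$, any extension of $h$ is again linear along the grid leaf through $s$, with bounded ratio. So it continues over $\D_r$ if $r$ is small enough. Lemma~\ref{lem:hartogs} provides $r'$.

Now take a typical pair $(c,y)$. Since $\vol(G_1)>0.9$, there are infinitely many $n$ with $c^n\pi y\in G_1$ and $c^n\sigma y\in G_1$. For large such $n$, the map $c^n$ sends a given compact disc of $W_c(\pi y)$ into the bidisc $\D_{r'}^2$ at $c^n\pi y$. So the leaf lifts through $y$.

Thus, for almost every $x$, the leaf $W_c(x)$ lifts through every point of $\pi^{-1}(x)$. On almost every leaf such points $x$ are dense, so the leaf is complete.
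\end{proof}

Let $U\subset X$ be the set of points having a neighborhood evenly covered by $\pi$, possibly with no sheet. It is open and $\Gamma$-invariant. Put $F=X\setminus U$.

\begin{lem}\label{lem:U}
The set $U$ is not empty.
\end{lem}

\begin{proof}
Take a typical $x\in G_1$, so that its two axes and almost all leaves of its grid are complete. For $y\in\pi^{-1}(x)$, embed the component of $y$ in the preimage of a fixed bidisc as a closed submanifold of some $\C^N$. Apply Lemma~\ref{lem:hartogs} to the local section of $\pi$ through $y$. It shows that all these sections extend to one bidisc $\D_{r'}^2$.

Let $r\leq r'/2$ be small, and let $y'\in S$ lie over $\D_{r/10}^2$. Moving $y'$ slightly, we may assume that $\pi y'$ is on a complete leaf. By Lemma~\ref{lem:cross}, this leaf joins $\pi y'$ inside $\D_r^2$ to a complete leaf of the grid, which leads to an axis and then to $x$. The resulting path stays in $\D_{2r}^2$ and lifts to $S$. So $y'$ belongs to one of the sections above, and $\D_{r/10}^2$ is evenly covered.
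\end{proof}

\subsection{The covering property}

\begin{lem}\label{lem:max}
No smooth strictly plurisubharmonic function $\rho$, defined near a point $q\in F$, has a local maximum on $F$ at $q$.
\end{lem}

\begin{proof}
Suppose that there is one. Subtracting $\e|z-q|^2$, we make the maximum strict and the real Hessian non-degenerate. We may also assume that $d\rho(q)\neq0$. Otherwise, add a small linear function to $\rho$; the maximum on $F$ is then attained near $q$. If it were always attained at the critical point, $F$ would contain a neighborhood of $q$, contradicting the maximum principle.

For a suitable small neighborhood $B$ of $q$, the set $O=B\cap\{\rho>\rho(q)\}$ is contractible and contained in $U$. So $\pi^{-1}(O)$ is a union of sections. Since $\{\rho\leq\rho(q)\}$ is strictly pseudoconvex and the components of $\pi^{-1}(B)$ are Stein, Hartogs' theorem extends all these sections to one ball $B'$ around $q$.

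Let $B''\Subset B'$ be a smaller ball, and take $\e>0$ such that $\rho-\e|z-q|^2$ is plurisubharmonic. Apply the maximum principle to this function on a complete leaf passing close enough to $q$. It shows that the leaf reaches $O$ without leaving $\overline{B''}$. As in Lemma~\ref{lem:U}, every point of $S$ over a small neighborhood of $q$ therefore belongs to one of the extended sections. So $q\in U$, a contradiction.
\end{proof}

Each loxodromic $f\in\Gamma$ has Green currents $T_f^\pm$, whose classes are nef and isotropic. Let $\Theta$ be a sum of finitely many classes $[T_f^-]$ that span the same subspace as all of them. This subspace is $\Gamma$-invariant, $\Theta$ is nef, and $\Theta^2>0$. The curves orthogonal to $\Theta$ are exactly the components of $D_\Gamma$.

Choose an effective real divisor $E$ with support $D_\Gamma$ and negative intersection with each of its components. The nef cone of a K3 surface is locally polyhedral inside the positive cone. So $\Theta-[E]$ is a K\"ahler class if $E$ is small.

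\begin{pro}\label{pro:covering}
The set $F$ is contained in $D_\Gamma$. Hence $\pi$ is a covering over $X\setminus D_\Gamma$.
\end{pro}

\begin{proof}
Let $R\neq0$ be a positive $dd^c$-closed $(1,1)$-current supported on $F$. We claim that $[R]\cdot[E]<0$.

Otherwise $[R]\cdot\Theta>0$, so $[R]\cdot[T_f^-]>0$ for some loxodromic $f$. The normalized pull-backs $(f^n)^*R$ then have classes converging to a positive multiple of $[T_f^+]$. By Dinh and Sibony \cite[\S7]{DS}, $T_f^+$ is the only positive $dd^c$-closed current in its class. As $F$ is closed and invariant, $\supp T_f^+\subset F$.

The orbit of the ray of $[T_f^+]$ is dense in the limit set of $\Gamma$. By the uniqueness recalled in \S\ref{par:currents}, almost every $T_b$ is a limit of normalized translates of $T_f^+$. So $\supp T_b\subset F$. This contradicts Lemmas~\ref{lem:support} and~\ref{lem:U}, and proves the claim.

Write $dd^cu=E+\omega$, where $\omega$ is a smooth form in the class $-[E]$. The function $u$ is smooth off $D_\Gamma$ and tends to $-\infty$ along $D_\Gamma$; we take $u=0$ if $D_\Gamma$ is empty. By the claim, $\langle R,\omega\rangle>0$ for every non-zero positive $dd^c$-closed current $R$ on $F$.

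Apply the Hahn--Banach theorem to the compact convex set of all positive currents of mass $1$ supported on $F$. It gives a smooth function $\varphi$ with $\omega+dd^c\varphi>0$ at every point of $F$. Then $\rho=u+\varphi$ is strictly plurisubharmonic near $F\setminus D_\Gamma$. If this set were not empty, $\rho$ would attain its maximum on it, contradicting Lemma~\ref{lem:max}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
An element $\sigma\in\mathcal R_\Gamma$ commutes with an iterate of each loxodromic $f\in\Gamma$. So the involution $-\sigma^*$ of $H^{1,1}(X;\R)$ fixes $[T_f^-]$, and hence $\Theta$. The product of two elements of $\mathcal R_\Gamma$ is thus an automorphism fixing $\Theta$. Since $\Theta^2>0$ and $\Aut(X)$ acts faithfully on $H^2(X;\Z)$, there are only finitely many such automorphisms. So $\mathcal R_\Gamma$ is finite.

Let $\mu$ be hyperbolic and ergodic, and apply Proposition~\ref{pro:leafwise}. If $P_x=\{0\}$, Proposition~\ref{pro:secants} gives (a).

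If $P_x=T_xX$, the conditional measures of $\mu$ on unstable leaves are absolutely continuous. By absolute continuity of the stable holonomy, the points whose random orbits equidistribute to $\mu$ form a set of positive volume. By Proposition~\ref{pro:ergodic}, $\mu=\vol$.

Suppose finally that $P_x$ is a plane. By Proposition~\ref{pro:covering} and simple connectedness, almost every germ $\sigma_x$ extends meromorphically to $X\setminus D_\Gamma$. Contracting $D_\Gamma$ to finitely many normal points and applying Levi's theorem, we see that $\sigma_x$ is a rational map $X\dashrightarrow\overline X$. It is birational because $\sigma_x^2=\mathrm{id}$. By minimality of K3 surfaces, it is a real structure.

There are countably many real structures, and $x\mapsto\sigma_x$ is equivariant. So the image of $\mu$ under this map is carried by a finite orbit for conjugation by $\Gamma$, and $\sigma_x\in\mathcal R_\Gamma$. Hence $\mu$ lifts to the compact smooth surface $\widehat Y=\bigsqcup_{\sigma\in\mathcal R_\Gamma}\Fix(\sigma)$, on which $\Gamma$ preserves the area $|\Omega|$.

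On $\widehat Y$, the measure $\mu$ is hyperbolic, with absolutely continuous conditional measures on the unstable curves. As before, its basin has positive area. By Birkhoff's theorem, $\mu$ is the normalized restriction of the area to this basin. This is (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Contracting $D_\Gamma$ gives a K3 surface $X_0$ with rational double points. By a theorem of Campana \cite{Campana}, either $\pi_1(X\setminus D_\Gamma)$ is finite, or $X_0$ is the quotient of a torus by a finite group acting freely in codimension one. In the second case $\Gamma$ lifts to affine maps and is a Kummer group, which is excluded.

In the first case, the universal cover of $X\setminus D_\Gamma$ is the smooth locus of a K3 surface with rational double points. Let $\widetilde X$ be its minimal resolution. The lifts of the elements of $\Gamma$ form a finitely generated non-elementary group $\widetilde\Gamma\subset\Aut(\widetilde X)$, and $D_{\widetilde\Gamma}$ is the exceptional locus. So $\widetilde X\setminus D_{\widetilde\Gamma}$ is simply connected.

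By Lemma~\ref{lem:directions}, a hyperbolic ergodic measure gives no mass to $D_\Gamma$. Its lift that is invariant under the deck group is ergodic and hyperbolic for $\widetilde\Gamma$. The volume of $\widetilde X$ is hyperbolic too. Apply Theorem~\ref{thm:B} on $\widetilde X$, and let $Y$ be the closure of the image in $X\setminus D_\Gamma$ of the real loci. The covering map is algebraic and respects the $2$-forms up to a constant, so the conclusion descends to $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
First, $D_\Gamma=\emptyset$. Otherwise, average the inequality defining uniform expansion over the tangent lines of $D_\Gamma$, with respect to area. Each element of $\Gamma$ preserves the total area of $D_\Gamma$, so Jensen's inequality shows that this average is at most $0$.

Uniform expansion gives a positive exponent for every stationary measure. By Roda's theorem \cite[Thm.~1.1]{Roda}, every ergodic stationary measure is therefore invariant. All invariant measures, including $\vol$, are hyperbolic, so Theorem~\ref{thm:B} applies.

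The action on $\widehat Y$ is uniformly expanding and preserves the area. By the theorem of Dolgopyat and Krikorian \cite{DK}, together with the passage to finite index subgroups in \cite[\S3]{CDhyp}, the area is ergodic on the orbit of each connected component. The subset in (b) is thus such an orbit, and there are finitely many of them.
\end{proof}

\end{document}
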